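\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Semi-stable log flips in dimension seven]
{On termination of semi-stable log flips in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem{step}{Step}
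\newtheorem{say}[thm]{}

\begin{document}

\begin{abstract}
We prove that semi-stable log flips terminate in dimension at most $6$,
and in dimension $7$ when the log canonical divisor is relatively
pseudo-effective. More precisely, an infinite sequence of $7$-fold
semi-stable log flips must change the generic fiber infinitely often.
\end{abstract}

\maketitle

\section{Introduction}

The termination conjecture predicts that there is no infinite chain of
log flips
$$
\begin{matrix}
(X_0,B_0) & \dashrightarrow & (X_1,B_1) & \dashrightarrow & (X_2,B_2)
&\dashrightarrow\cdots\\
\ \ \ \ \searrow & & \swarrow\ \ \searrow & & \swarrow\ \ &\\
 & Z_0 & & Z_1 & &
\end{matrix}
$$
Fujino \cite{F1} verified it for semi-stable flips of $4$-folds. He
assumed the existence of flips, which is now a theorem \cite{BCHM}. In
dimension $4$ the conjecture has since been proved for all projective lc
pairs with rational boundary \cite{O1}, building on \cite{AHK}. In
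arbitrary dimension it is known for klt pairs with big boundary
\cite{Ha}. The argument of Tran \cite[Section 2]{Tr} reduces termination
over a curve in dimension $n$ to termination in dimension $n-1$, and so
covers semi-stable flips of $5$-folds.

Our aim is to reach dimension $7$. This reduction does not suffice
there, because termination is open for $6$-folds. The ground field is
$\C$, and all boundaries are rational.

\begin{thm}[Termination of semi-stable log flips]\label{main}
Let $(X,B)$ be a projective $\Q$-factorial dlt pair with $\dim X\le 7$.
Let $f:X\to Y$ be a surjection onto a projective variety, and let
$g:Y\to C$ be a flat morphism to a smooth curve. Assume that
$h:=g\circ f$ is a dlt morphism {\em(Definition \ref{dltmor})}. Then a
sequence of extremal $(K_X+B)$-flips over $Y$ is finite in each of the
following cases.
\begin{itemize}
\item[(1)] $\dim X\le 6$.
\item[(2)] $K_X+B$ is pseudo-effective over $Y$.
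\item[(3)] $\dim Y\ge 2$.
\item[(4)] Only finitely many of the flipping loci dominate $C$.
\end{itemize}
\end{thm}

We do not settle the remaining case in dimension $7$. It is equivalent
to termination for all projective $6$-folds (Remark \ref{left}). Along
the way we prove termination in dimension $5$ (Corollary \ref{five}).
The paper \cite{Tr} mentions recent work of J.~Liu on $5$-fold flips,
which we have not seen. We claim no priority for that corollary or for
its consequences in dimension $6$.

The main tool is a local inequality, Theorem \ref{key}~(1). Let $S$ be a
klt fiber of dimension $d$ in a family over an $m$-dimensional base, and
let $D$ be a divisor on the total space that is Cartier away from $S$.
Then the fractional values of $D$ are realized by pairs of valuations
$v_+,v_-$ over $S$ with opposite fractional parts, whose log
discrepancies satisfy
$$
A_S(v_+)+A_S(v_-)\le d-m.
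$$
For a semi-stable $7$-fold the right hand side is $5$. A large index
therefore produces many valuations whose log discrepancy is at most
slightly larger than $2$. A weighted difficulty bounds their number.

Indices were already bounded for the sake of termination in \cite{F1},
and more recently in \cite{HQZ}. The use of orbifold curves to bound log
discrepancies appears in \cite{LZ}, for isolated Fano cones. Other debts
are recorded where they occur.

We rely on the following three theorems.

\begin{thm}[{\cite[Theorem 1.1]{Xu}}]\label{xu}
The smooth locus of a klt Fano variety of positive dimension contains a
free rational curve.
\end{thm}

The next statement is what the induction in the proof of
\cite[Theorem 4.2.1]{F2} establishes.

\begin{thm}[Special termination]\label{st}
Assume that flips of projective lc pairs terminate in dimension at most
$k$. In a sequence of extremal flips of a projective $\Q$-factorial dlt
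pair, all but finitely many flipping loci are disjoint from the lc
centers of dimension at most $k$.
\end{thm}

The last one combines the existence of minimal models \cite{O2} with
abundance \cite{O3}. It is needed only for case (2) of Theorem
\ref{main}.

\begin{thm}[Non-vanishing]\label{nv}
If $(X,B)$ is a projective lc pair and $K_X+B$ is pseudo-effective, then
$K_X+B$ is $\Q$-linearly equivalent to an effective divisor.
\end{thm}

\begin{notation}
We follow \cite{KM}. A {\em valuation} over a normal variety $S$ means
$v=k\ord_E$, where $E$ is a prime divisor over $S$ and $k$ is a positive
integer. Its center is $c(v)$, and its log discrepancy is
$A_{S,B}(v)=k(1+a(E,S,B))$. We put $A_S=A_{S,0}$. Congruences of
rational numbers are modulo $\Z$, so that
$A_{S,B}(v)\equiv -v(K_S+B)$. An {\em arc} is a morphism
$\gamma:\Spec K[[t]]\to S$, where $K\supset\C$ is a field. We write
$\gamma(D)$ for its order along a function or a $\Q$-Cartier divisor $D$.
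\end{notation}

\section{Preliminaries}

Here we fix the terminology and quote some standard facts.

\begin{defn}\label{dltmor}
A non-constant morphism $h:(X,B)\to C$ to a smooth curve is {\em dlt} if
$(X,B+h^*P)$ is dlt for all closed points $P\in C$.

A {\em flip} of an lc pair is a diagram $X\to Z\leftarrow X^+$ of small
projective birational morphisms of normal varieties, not isomorphisms,
such that $-(K_X+B)$ and $K_{X^+}+B^+$ are ample over $Z$. It is
{\em extremal} if $X$ is $\Q$-factorial and $\rho(X/Z)=1$.
\end{defn}

\begin{say}\label{lift}
The flipping locus $\Exc$ and the flipped locus $\Exc^+$ are the
preimages of one closed subset of $Z$. Log discrepancies do not decrease
under a flip, and they increase for valuations centered in these loci
\cite[Lemma 3.38]{KM}.

A sequence of flips $X_i\to Z_i\leftarrow X_{i+1}$ of projective lc
pairs {\em lifts} to $\Q$-factorial dlt modifications $X_i'\to X_i$.
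These extract only divisors of log discrepancy zero, and
$X_i'\dashrightarrow X_{i+1}'$ is a non-empty finite MMP over $Z_i$
(see \cite[Theorem 4.1]{B2} and \cite[Lemma 3.2]{LMT}). All but finitely
many steps of the lifted sequence are extremal flips.
\end{say}

\begin{say}\label{ambro}
For a proper subvariety $G$ of an lc pair, let $\mld_G$ be the least log
discrepancy of a divisor with center $G$. On closed points the function
$x\mapsto\mld_x$ is constructible and takes finitely many values.
Moreover $\mld_x=\mld_G+\dim G$ for a general point $x\in G$. See
\cite[Section 2]{Am}.
\end{say}

We use Hensel's lemma in the following form.

\begin{lem}[{\cite[Lemme 1]{El}}]\label{elkik}
Let $A_0$ be a noetherian ring and $I\subset A_0[z_1,\dots,z_N]$ an
ideal. There is an ideal $\mathfrak h\subset A_0[z_1,\dots,z_N]$ which
cuts out on $V(I)$ the non-smooth locus over $A_0$ and has the following
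property. Let $\cA$ be a complete noetherian local domain over $A_0$,
let $a\in\cA^N$, and let $u\in\mathfrak h(a)$ be a non-zero non-unit. If
$I(a)\subset u^3\cA$, then $I(a')=0$ for some $a'\equiv a\bmod u^2$.
\end{lem}

\begin{lem}[{\cite[Section 2]{ELM}}]\label{elm}
Let $\beta$ be the generic point of an irreducible closed cylinder of
codimension $c$ in the arc space of $\mathbb A^d$. If $\beta(0)$ is not
the generic point of $\mathbb A^d$, then $\ord_\beta$ is a valuation in
our sense, of log discrepancy at most $c$.
\end{lem}

\begin{ex}\label{product}
If $(V,\Delta)$ is a projective $\Q$-factorial dlt pair, then
$(V\times\mathbb P^1,\Delta\times\mathbb P^1)\to\mathbb P^1$ is a dlt
morphism. Every extremal flip of $(V,\Delta)$ induces an extremal flip
of the product whose flipping locus dominates $\mathbb P^1$.
\end{ex}

\section{Preparation I: arcs}

The goal of this section is Theorem \ref{key}. We first show that
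suitable arcs can be moved off the singular locus. The idea of following
an MMP and removing the contact with each exceptional divisor by means
of a free curve comes from \cite{Xu} and \cite{CT}.

\begin{say}\label{setting}
Let $S$ be an affine klt variety, and let $\pi:\widetilde S\to S$ be a
projective log resolution with exceptional locus $\bigcup E_j$. Put
$U=S\setminus\pi(\bigcup E_j)$. Consider an arc on $S$ over $K$ whose
generic point maps to $U$. We call it {\em movable} if, after a finite
extension of $K$, it is the restriction to $\sigma=0$ of a morphism
$\Spec K[[t,\sigma]]\to S$ that maps $\{\sigma\ne0\}$ into $U$.
\end{say}

\begin{lem}\label{glue}
Let $\cA$ be $K[[x,\tau]]$ or $K[[x,y,\tau]]/(xy-\tau^e)$. Put
$R=\cA[1/\tau]$, and let $u_0\in\{1,x\}$ and $b\ge1$. Let
$\phi:\Spec\cA\to S$ map the generic point to $U$. Assume that the arc
$\Spec\widehat R_q\to S$ is movable for every closed point $q$ of
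$\Spec R[1/u_0]$ with $\phi(q)\notin U$. Then, after a finite extension
of $K$ and replacing $\tau$ by a root of $\tau$, there is
$\phi'\equiv\phi\bmod\tau u_0^b$ that maps $\Spec R[1/u_0]$ into $U$.
\end{lem}

\begin{proof}
The ring $R$ is a Dedekind domain, and there are finitely many such
points $q$. After the base change, their arcs extend to morphisms
$\Psi_q:\Spec\widehat R_q[[\sigma]]\to S$ as in \ref{setting}. Embed $S$
in $\mathbb A^N$ with ideal $I$. Shrink the ideal $\mathfrak h$ of Lemma
\ref{elkik} so that it cuts out $S\setminus U$. Choose $l\ge1$ such that
each $\mathfrak h(\Psi_q)$ contains the $l$-th power of the maximal
ideal. If $u_0$ vanishes at a point $q_0\in\Spec R$, add $q_0$ to the
list with $\Psi_{q_0}=\phi$, and enlarge $b$ so that
$u_0^b\in\mathfrak h(\phi)\widehat R_{q_0}$.

Delete the listed points from $\Spec R$. Over the resulting affine
scheme, the $3l$-jets of $S$ along $\phi$ form an iterated torsor under
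a vector bundle, hence a scheme isomorphic to a vector bundle. So there
is a section that is arbitrarily close to $\Psi_q\bmod\sigma^{3l+1}$ at
every listed point. Its coordinates give $\Psi\in R[\sigma]^N$ with
$$
\Psi\equiv\phi\bmod u_0^{3b}\sigma,\qquad
I(\Psi)\subset u_0^{3b}\sigma^{3l+1}R[\sigma].
$$
By Nakayama's lemma, $u_0^b\sigma^l$ lies in $\mathfrak h(\Psi)$ at every
point of $\{\sigma=0\}$. Thus
$(1+\sigma g)u_0^b\sigma^l\in\mathfrak h(\Psi)$ for some $g\in R[\sigma]$.

Let $\tau^c$ clear the finitely many denominators in these relations.
For $n>4c$ put $a=\Psi(\tau^n)$ and $u=u_0^b\tau^{nl+c}$. Then
$a\in\cA^N$, $a\equiv\phi\bmod\tau u_0^b$, $u\in\mathfrak h(a)$, and
$I(a)\subset u^3\cA$. Lemma \ref{elkik} gives a solution
$\phi'\equiv a\bmod u^2$, and we still have $u\in\mathfrak h(\phi')$.
\end{proof}

\begin{lem}\label{orb}
Let $(F,\Delta)$ be a projective klt pair with $\dim F>0$,
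$\Delta=\sum(1-1/m_P)P$ for integers $m_P$, and $L=-(K_F+\Delta)$ ample.
Let $\Xi\supset\operatorname{Sing}F$ be closed of codimension at least
$2$. Through a general point of $F$ there is a non-constant map
$c:\mathbb P^1\to F\setminus\Xi$ such that each divisor $c^*P$ is
divisible by $m_P$.
\end{lem}

\begin{proof}
Put $R=\bigoplus_{n\ge0}H^0(F,\lfloor nL\rfloor)$. The cone $\Spec R$ is
klt with canonical module $R(-1)$ (see \cite{Ko}). Give $z$ degree $1$.
The $\mathbb G_m$-action on $\Spec R[z]$ is free in codimension one, so
$\overline F=\operatorname{Proj}R[z]$ is a klt Fano variety. Away from
the vertex, $\overline F$ maps to $F$ with one-dimensional fibers, and
the pull-back of $P$ is $m_P$ times a Weil divisor. By Theorem \ref{xu},
the smooth locus of $\overline F$ contains a free rational curve. A
general deformation of it passes through a general point, and it misses
the vertex and the preimage of $\Xi$. Its projection to $F$ is the
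required map.
\end{proof}

\begin{prop}\label{move}
There are an integer $e>0$ and dense open sets $E_j^\circ\subset E_j$
with the following property. If an arc on $\widetilde S$ is centered in
$E_j^\circ$ and its order along $E_j$ is a finite multiple of $e$, then
its image on $S$ is movable.
\end{prop}

\begin{proof}
Since $S$ is klt, a $(K_{\widetilde S}+\sum E_j)$-MMP over $S$ with ample
scaling contracts every $E_j$ \cite[Theorem 3.4]{B2}. We treat the
divisors in the reverse order of their contraction. Let $V\to V'$ be the
step that contracts $E=E_j$. Let $E_k$ run over the other exceptional
divisors surviving on $V$. For these the assertion holds with a common
$e$. We take $e$ so large that $-(K_V+E+\sum(1-1/e)E_k)$ is ample over
$V'$. Adjunction gives a klt pair $(E,\Delta)$ with standard
coefficients.

At a codimension two point of $V$ on $E$, the dlt pair $(V,E+\sum E_k)$
is either simple normal crossing, or plt with a cyclic quotient
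singularity. Hence there is a closed set $\Xi\subset V$, with
$\Xi\cap E$ of codimension at least $2$ in $E$, such that:
\begin{itemize}
\item each point of $V\setminus(\Xi\cup E)$ lies over $U$, or lies on
some $E_k^\circ$ where $V$ is isomorphic to $\widetilde S$;
\item taking $e$-th roots of the $E_k$ on the canonical stack of
$V\setminus\Xi$ gives a smooth stack $\mathcal V$, in which $E$ becomes a
smooth divisor $\mathcal E$, the root stack of $(E\setminus\Xi,\Delta)$.
\end{itemize}
Apply Lemma \ref{orb} to the general fibers of $E\to V'$. The resulting
maps $\mathbb P^1\to\mathcal E$ lie in countably many families. So one
family is dominant, and its general member is free. We obtain a dense
open set $E^\circ$ and an integer $e'>0$ with the following property.
Through each $K$-point of $E^\circ$, after a finite extension of $K$,
there is $c:\mathbb P^1\to\mathcal E$ with $c^*T_{\mathcal E}$ nef and
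$\deg c^*\cO(\mathcal E)=-e'$. By composing with self-maps of
$\mathbb P^1$, we may replace $e'$ by any multiple. Shrink $E^\circ$ so
that it meets no other exceptional divisor and
$\mathcal V\simeq\widetilde S$ along it.

Take an arc centered in $E^\circ$ of order $e'$ along $E$, and such a
curve $c$ through its center. Let $\mathsf B$ be the blow-up of
$\Spec K[[x,\tau]]$ at the origin. Let $\mathsf P$ be the exceptional
curve and $\mathsf A$ the strict transform of $\{\tau=0\}$. The divisors
$e'\mathsf P$ and $\mathcal E$ define morphisms from $\mathsf B$ and
$\mathcal V$ to $[\mathbb A^1/\mathbb G_m]$. The second one is smooth,
with relative tangent bundle $\mathcal T=T_{\mathcal V}(-\log\mathcal E)$.
The curve and the arc glue to a morphism
$\mathsf P\cup\mathsf A\to\mathcal V$ over $[\mathbb A^1/\mathbb G_m]$.

For $n\ge1$, the obstruction to extending this morphism from
$n\mathsf P+\mathsf A$ to $(n+1)\mathsf P+\mathsf A$ lies in
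$H^1(\mathbb P^1,c^*\mathcal T(n-1))$. This group is zero, because
$c^*\mathcal T$ is an extension of $c^*T_{\mathcal E}$ by $\cO$. By
Grothendieck's existence theorem we get a morphism
$\mathsf B\to V\setminus\Xi$ that extends the arc. The preimage of $E$ is
$\mathsf P$, and the pull-back of each $E_k$ is divisible by $e$. Since
$S$ is affine, it induces $\Spec K[[x,\tau]]\to S$. By induction, Lemma
\ref{glue} applies with $u_0=1$. So the arc is movable.
\end{proof}

\begin{thm}\label{key}
Let $X$ be a normal variety with $K_X$ $\Q$-Cartier, and let $h:X\to T$
be a flat morphism to a smooth variety of dimension $m\ge0$. Assume that
the scheme-theoretic fiber $S=h^{-1}(P)$ over a closed point is a klt
variety of dimension $d$. Let $D$ be a $\Q$-Cartier Weil divisor on $X$
whose support does not contain $S$, and let $E$ be an exceptional
divisor over $S$.
\begin{itemize}
\item[(1)] Assume that $D$ is Cartier on $X\setminus S$. For every
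positive integer $k$ with $k\ord_ED\notin\Z$, there are valuations
$v_+,v_-$ over $S$ such that
\begin{gather*}
A_S(v_\pm)\equiv\pm kA_S(E),\qquad v_\pm(D)\equiv\pm k\ord_ED,\\
A_S(v_+)+A_S(v_-)\le d-m.
\end{gather*}
\item[(2)] Assume that $m=0$ and $D\ge0$. Let $g$ be a regular function
that vanishes at some point of $c(E)$. Then there is a valuation $v$
centered in $c(E)\cap\{g=0\}$ with $A_S(v)\le A_S(E)+1$ and
$v(D)\ge\ord_ED$.
\end{itemize}
\end{thm}

Equality holds in (1) for $X=\mathbb A^3/\frac1r(1,-1,1)$, $h=xy+z^r$,
and $D=K_X$. The proof applies Krull's principal ideal theorem to a
finite-dimensional space of curves, in the spirit of \cite{Dr}.

\begin{proof}
We prove both statements together.
\setcounter{step}{0}
\begin{step}[A degenerating curve]
Shrink $X$ to an affine neighborhood of a closed point $s\in c(E)$, with
$g(s)=0$ in case (2). In case (1) we replace $D$ by a linearly equivalent
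effective divisor not containing $S$. Choose $p:X\to\mathbb A^d$ with
$p|_S$ generically \'etale, and let $\cR$ be the ramification divisor of
$(p,h):X\to\mathbb A^d\times T$. Since $h$ is smooth along the smooth
locus of $S$, the divisor $\cR|_S$ is the ramification divisor of $p|_S$.
In particular, it is a canonical divisor. We may assume that $rD$ and
$r\cR$ are the divisors of functions $f_1$ and $f_2$.

Take $\pi$ as in \ref{setting} with $E=E_1$. Take $e$ as in Proposition
\ref{move}, divisible by $r$, and larger than $k$ in case (1). Fix a
non-zero function $J$ on $S$ that is divisible by $f_1f_2$ and vanishes
outside $U$. Then $(p,h)$ is \'etale along $\{J\ne0\}$. Lemma \ref{elkik}
for $S\to\mathbb A^d$ gives:
\begin{itemize}
\item[(H)] For every $\mu$ there is $l$ with the following property. If
$\alpha$ is an arc on $S$ with $\alpha(J)\le\mu$, then every arc
congruent to $p\alpha$ modulo $t^{l+1}$ lifts to an arc on $S$ congruent
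to $\alpha$ modulo $t^{\mu+1}$.
\end{itemize}
In particular, an arc $\gamma$ with $\gamma(J)<\infty$ can be perturbed
in arbitrarily high order so that $p\gamma$ becomes polynomial. We do
this for the arcs $\gamma$ chosen below.

In case (1), let $\gamma$ be an arc over $\C$ transversal to $E$ at a
general point. Put $k'=e-k$, $\cA=\C[[x,y,\tau]]/(xy-\tau^e)$, and
$$
z=(x-\tau^{k'})^e/x^{k'}.
$$
The binomial expansion shows that $z\in\cA$ and
$z\equiv x^k\pm y^{k'}\bmod\tau$. On $\{\tau\ne0\}$ the function $z$ has
a single zero, of order $e$. Apply Proposition \ref{move} and Lemma
\ref{glue} to $\pi\circ\gamma(z)$. After replacing $\tau$ by a root, and
$e$ accordingly, we get $\phi:\Spec\cA\to S$ that maps $\{\tau\ne0\}$
into $U$. Its {\em branches}, that is, its restrictions to the
components of $\{\tau=0\}$, are $\gamma(x^k)$ and $\gamma(\pm y^{k'})$.

In case (2), put $\cA=\C[[x,\tau]]$. Choose local coordinates
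$z_1,\dots,z_d$ at a point of $E$ over $s$, such that the exceptional
divisors through it are $E_j=\{z_j=0\}$ for $j\le n$. Choose $\gamma$
centered there, with $\gamma(J)<\infty$, $z_1=xw_1$, and $z_j=x^ew_j$ for
$2\le j\le n$, where the $w_j\in\C[[x]]$ are units. For very general
$g_j\in\tau\C[[\tau]]$, extend $\gamma$ to $\Spec\cA$ by
$$
z_1=x(w_1+g_1),\qquad z_j=(x-j\tau)^e(w_j+g_j)\quad(2\le j\le n),
$$
and by $z_j=z_j(\gamma)+g_j$ for $j>n$. For $2\le j\le n$ the curve
$\{x=j\tau\}$ has Zariski dense image in $E_j$. So Lemma \ref{glue}
applies with $u_0=x$ and $b\gg0$. We get $\phi:\Spec\cA\to S$ with the
single branch $\gamma$. On $\{\tau\ne0\}$, its lift to $\widetilde S$
meets the exceptional locus only at $x=0$. There it meets $E$ alone,
transversally.

In both cases let $\nu$ be the sum of the orders of $\cR$ along the
branches. Put $a=0$ in case (1) and $a=A_S(E)$ in case (2).
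\end{step}

\begin{step}[A family of curves]
Fix a large integer $M$. Let $\mathcal Q$ be the space of $d$-tuples of
linear combinations of $1,x,\dots,x^M$ and, in case (1), also of
$y,\dots,y^M$. Let $\cO$ be the completed local ring of
$\mathbb A^1_\tau\times T\times\mathcal Q$ at $(0,P,0)$, and let $Q$ be
the universal tuple. For a complete local $\cO$-algebra $\cO'$ with
residue field $\C$, put $\cA_{\cO'}=\cA\widehat\otimes_{\C[[\tau]]}\cO'$.
A {\em lift} over $\cO'$ is a $T$-morphism $\Phi:\Spec\cA_{\cO'}\to X$
with $p\Phi=p\phi+Q$ that agrees with $\phi|_{\tau=0}$ on the closed
fiber.

There is an ideal $\mathcal I\subset\cO$ such that a lift exists if and
only if $\mathcal I\cO'=0$, and the lift is then unique. To see this, we
may assume that $\cO'$ is artinian. By \'etaleness there is a unique
solution over each punctured branch $\cO'((x))$, $\cO'((y))$. We must
express that its coordinates come from $\cA_{\cO'}$. In case (2), this
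means that their polar parts vanish. In case (1), a pair
$(\sum a_ix^i,\sum b_iy^i)$ comes from $\cA_{\cO'}$ if and only if
$a_{-i}=\tau^{ei}b_i$ and $b_{-i}=\tau^{ei}a_i$ for all $i\ge0$. These
equations generate $\mathcal I$.

Now put $K=\C((\tau))$ and $R=\cA[1/\tau]$, and deform $\phi|_{\Spec R}$
over artinian $K$-algebras. In case (1) we deform it into the fibers of
$h$. In case (2) we deform its lift to $\widetilde S$, keeping the
pull-back of $E$ equal to $\{x=0\}$. These deformations are
unobstructed, since $\Spec R$ is affine. They are governed by
$\mathcal T=\phi^*T_S$ and by $\mathcal T=\phi^*T_{\widetilde S}(-\log E)$,
respectively. The module $\cA/(\phi^*f_2)$ is free of rank $r\nu$ over
$\C[[\tau]]$. Hence the cokernel of $dp:\mathcal T\hookrightarrow R^d$
has dimension $\nu+a$ over $K$.

For $M$ large, $\mathcal Q\otimes K$ surjects onto this cokernel. So the
deformations $\Phi$ for which $p\Phi-p\phi$ is a tuple $Q$ as above are
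still unobstructed. They form a formal family over $K[[c_1,\dots,c_{n_0}]]$,
where
$$
n_0=m+\dim\mathcal Q-\nu-a,
$$
and the coordinates on $T\times\mathcal Q$ generate the ideal $(c)$. Each
truncation of this family is defined over
$\C[[\tau]][c/\tau^N]/(c/\tau^N)^i$ for some $N$, and there it is a lift.
We obtain a homomorphism $\cO/\mathcal I\to K[[c]]$. Let $\cO_1$ be its
image, and let $\Phi$ be the lift over $\cO_1$.

The prime $\mathfrak p=\cO_1\cap(c)$ has quotient $\C[[\tau]]$, and the
completion of $(\cO_1)_{\mathfrak p}$ surjects onto $K[[c]]$. Hence
$\dim\cO_1\ge n_0+1$. In case (1), choose a quotient domain $\cO_2$ of
$\cO_1/(\tau)$ with $\dim\cO_2\ge n_0$. In case (2), the section $x=0$
maps into $c(E)$. Here we choose a quotient domain $\cO_2$ of
$\cO_1/(\tau,\Phi^*g|_{x=0})$ with $\dim\cO_2\ge n_0-1$.
\end{step}

\begin{step}[Orders of contact]
Let $f$ be $f_1$ or $f_2$. Put $o=0$ in case (1) and $o=\ord_Ef$ in case
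(2). The module $\cA_{\cO_1}/(\Phi^*f)$ is finite and free over $\cO_1$.
Let $\chi(\xi)$ be the characteristic polynomial of $x$ on it. On each
truncation of the formal family, the divisor of $\Phi^*f$ is $o\{x=0\}$
plus $r$ times an effective relative Cartier divisor. So $\chi(\xi)$ is
$\xi^o$ times the $r$-th power of a monic polynomial over $K[[c]]$. The
coefficients of a monic $r$-th root are polynomials over $\Q$ in those
of its power. Thus the same holds over $\cO_1$, and hence over $\cO_2$.

Let $L$ be an algebraic closure of the fraction field of $\cO_2$.
Consider the branch $\Phi_+:\Spec\cO_2[[x]]\to X$, which deforms the
$x$-branch $\gamma_+$ of $\phi$. By Weierstrass preparation, $\Phi_+^*f$
has $\gamma_+(f)$ zeros in $L$, counted with multiplicity. We have just
shown that the zeros other than $0$ have multiplicities divisible by
$r$. The multiplicity of $0$ is therefore congruent to $\gamma_+(f)$
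modulo $r$. In case (2) it is at least $\ord_Ef$.

In case (1), it follows that $D$ is not Cartier at the image of the
$L$-point $x=0$. This point therefore lies on $S$, and so $\Spec\cO_2$
maps to $P\in T$. Thus in both cases the branches over $\cO_2$ lie in
$S$, and $\cO_2$ is a quotient of the completed local ring of
$\mathcal Q$. Consequently the coefficients of $Q$ generate a subfield of
$L$ of transcendence degree at least $\dim\cO_2$.
\end{step}

\begin{step}[Counting parameters]
Let $\xi_0=0$, and let $\xi_1,\dots,\xi_q$ be the distinct non-zero zeros
of $\Phi_+^*J$. Then $q\le\mu:=\gamma_+(J)$. Let $\alpha_j$ be the arc
over $L$ obtained by expanding $\Phi_+$ at $\xi_j$, and take $l$ as in
(H). Let $\kappa_j$ be the codimension of the closure of the $l$-jet of
$p\alpha_j$ in the space of $l$-jets of $\mathbb A^d_\C$.

Replace the coefficients of $p\alpha_j$ of order greater than $l$ by
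independent indeterminates, and lift the resulting arc to $S$ by (H). By
Lemma \ref{elm} and the ramification formula, the lift defines a
valuation $v_j$ over $S$ with
$$
A_S(v_j)+v_j(\cR)\le\kappa_j.
$$
It has the same center as $\alpha_j$, and the same values on $f_1$ and
$f_2$. For $j\ge1$, Step 3 gives $A_S(v_j)\equiv-v_j(\cR)\equiv0$. Since
$S$ is klt, this forces $A_S(v_j)\ge1$.

Since $M$ is large, $p\Phi_+$ is a polynomial of degree at most $M$, and
$M+1\ge(\mu+1)(l+1)$. By Hermite interpolation at the points $\xi_j$, the
coefficients of $p\Phi_+$ have transcendence degree at most
$$
q+d(M+1)-\sum_{j=0}^q\kappa_j\ \le\ d(M+1)-\gamma_+(\cR)-A_S(v_0).
$$

In case (1), put $v_+=v_0$, and define $v_-$ in the same way from the
other branch. Then
$$
m+d(2M+1)-\nu=n_0\le 2d(M+1)-\nu-A_S(v_+)-A_S(v_-).
$$
This is the desired inequality. The congruences follow from Step 3,
because $r$ divides $k+k'$. In case (2), put $v=v_0$. Then
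$$
d(M+1)-\nu-A_S(E)-1=n_0-1\le d(M+1)-\nu-A_S(v).
$$
The assertions on $c(v)$ and $v(D)$ follow from Steps 2 and 3.
\end{step}
This proves the theorem.
\end{proof}

Lower semicontinuity of minimal log discrepancies is the main theorem of
the preprint \cite{La}. The case that we need follows from Theorem
\ref{key}, independently of that paper.

\begin{cor}\label{lsc}
For a dlt pair $(S,B)$, the function $x\mapsto\mld_x$ on closed points
is lower semicontinuous. In particular, $\mld_x\le\dim S$.
\end{cor}

\begin{proof}
This is known in dimension at most $2$ \cite{Am}. By \ref{ambro}, it is
enough to show that $\mld_x\le\mld_G+1$ for every curve $G\ni x$. After
shrinking $S$, choose a function $g$ with $G\cap\{g=0\}=\{x\}$. Apply
Theorem \ref{key} (2) on a small $\Q$-factorialization, taking for $E$ a
divisor computing $\mld_G$ and for $D$ a multiple of $B$.
\end{proof}

\section{Preparation II: difficulty}

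The results of this section hold in every dimension $d\ge3$. We use a
variant of the weighted difficulty of \cite{AHK}. Our weight is
quadratic, and it is still positive slightly beyond $2$.

\begin{say}
For a variety $V$, put
$$
\beta(V)=\sum_k(-1)^k\dim\operatorname{Gr}^W_{2d-4}H^k_c(V,\Q).
$$
This number is additive for stratifications. If $\dim V\le d-2$, it
counts the components of dimension $d-2$. If $G$ is normal and projective
of dimension $d-1$, then $\beta(G)\ge0$. Indeed, $\beta(G)$ is the second
Betti number of a resolution minus the number of exceptional divisors.
\end{say}

The proof of the next lemma follows the method used for the branch
estimate in \cite{O1}.

\begin{lem}\label{betti}
Let $W$ be a projective terminal variety of dimension $d$. Let
$\mathcal N$ be the set of divisors $E$ over $W$ with $A_W(E)=2$ whose
center has codimension $3$. Then $\beta(W)\ge-\#\mathcal N$.
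\end{lem}

\begin{proof}
Recall that $W$ is smooth in codimension two. Let
$\pi:\widetilde W\to W$ be a projective resolution that is an isomorphism
over the smooth locus. The only possible negative term in $\beta(W)$
comes from $H^{2d-3}(W)$. It is bounded by the dimension of the kernel
of $H^{2d-3}(W)\to H^{2d-3}(\widetilde W)$.

Let $\mathcal K=IC_W[-d]$, a direct summand of $R\pi_*\Q$. The above
kernel is a quotient of $H^{2d-4}(W,\tau_{\ge1}\mathcal K)$. For $i\ge1$,
the support of $\mathcal H^i\mathcal K$ has codimension at least
$\max\{3,i+1\}$. So only $H^{2d-6}(W,\mathcal H^2\mathcal K)$ can
contribute. This group is the sum, over the codimension three components
$\Sigma$ of $\operatorname{Sing}W$, of the coinvariants of the local
system $\mathcal L=\mathcal H^2\mathcal K$ on an open subset of $\Sigma$.
On that subset $\mathcal L=R^2j_*\Q$, where $j$ is the inclusion of the
smooth locus, and the restriction $R^2\pi_*\Q\to\mathcal L$ is
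surjective.

Fix $\Sigma$, with generic point $\zeta$, and let $\rho$ be the dimension
of the coinvariants. Near $\zeta$, the fibers of $\pi$ have dimension at
most $2$ and $R^2\pi_*\cO=0$. So $R^2\pi_*$ kills every coherent quotient
of a trivial bundle there. By the exponential sequence, $H^2$ of a
general fiber over $\Sigma$ is spanned by line bundles. For a very
general fiber, these spread out over a finite cover of an open subset of
$\Sigma$. Hence the monodromy is finite. Taking norms, we find $\rho$
line bundles on $\pi^{-1}(\zeta)$ with independent classes in
$\mathcal L$.

By the same vanishing, these line bundles extend to all thickenings of
$\pi^{-1}(\zeta)$. By Grothendieck's existence theorem and Artin
approximation, they extend over an \'etale neighborhood
$(W',\zeta')\to(W,\zeta)$ with the same residue field. Thus
$\operatorname{Cl}(\cO_{W',\zeta'})$ has rank at least $\rho$.

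Take a small $\Q$-factorialization of $W'$. Its fiber over $\zeta'$ has
dimension at most one. By the base point free theorem, a divisor of
degree zero on all its curves is $\Q$-Cartier at $\zeta'$. So the fiber
contains at least $\rho$ curves. Their closures have codimension two in a
terminal variety, so blowing them up gives $\rho$ divisors of log
discrepancy $2$. Since $\widehat\cO_{W,\zeta}=\widehat\cO_{W',\zeta'}$,
they define distinct members of $\mathcal N$ with center $\Sigma$.
\end{proof}

\begin{say}\label{diff}
Fix $0<\delta\le1/2$. Let $(W,\Theta=\sum b_jG_j)$ be a projective
$\Q$-factorial pair of dimension $d$, with $b_j\ge0$, and write
$A=A_{W,\Theta}$. Assume that $A(E)\ge1+\delta$ for every exceptional
divisor $E$. Then $b_j\le1-\delta$, and $\mult_V\Theta\le1-\delta$ for
every subvariety $V$ of codimension two. Put
$$
w(a)=\max\{2+\delta-a,0\}^2,\qquad
\omega(b)=\sum_{k\ge1}w\bigl(1+k(1-b)\bigr)-w(2).
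$$
Let $n_{j,V}$ be the number of {\em branches} of $G_j$ along $V$, that
is, of prime divisors over $V$ on the normalization $G_j^\nu$. We define
\begin{align*}
\lambda_V(\Theta)&=\sum_{c(E)=V}w(A(E))-w(2)-\sum_jn_{j,V}\,\omega(b_j),\\
\mathcal D(W,\Theta)&=\sum_{\operatorname{codim}c(E)\ge3}w(A(E))
+\sum_V\lambda_V(\Theta)\\
&\qquad+w(2)\beta(W)+\sum_j\omega(b_j)\beta(G_j^\nu).
\end{align*}

These sums are finite. To see this, let $\Xi$ be a closed set of
codimension at least two that contains the singular loci of $W$ and of
$\bigcup G_j$. On a log resolution on which the preimage of $\Xi$ is a
divisor, every component of that divisor has log discrepancy at least
$1+\delta$. So a divisor centered in $\Xi$ with $A<2+\delta$ is monomial
on this resolution, and there are finitely many such divisors. Outside
$\Xi$, an exceptional divisor with $A<2+\delta$ has a center $V$ of
codimension two. If $V$ lies on no $G_j$, it is the blow-up of $V$. If
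$V\subset G_j$, it is one of the monomial divisors of log discrepancy
$1+k(1-b_j)$. Hence $\lambda_V=0$ for $V\not\subset\Xi$. By additivity of
$\beta$,
\begin{equation}\label{open}
\mathcal D(W,\Theta)=\sum_{c(E)\subset\Xi}w(A(E))
+w(2)\beta(W\setminus\Xi)+\sum_j\omega(b_j)\beta(G_j\setminus\Xi).
\end{equation}
\end{say}

\begin{lem}\label{mono}
Lowering the coefficients $b_j$ increases neither $\lambda_V$ nor
$\mathcal D$. In particular, $\lambda_V(\Theta)\ge\lambda_V(0)=0$.
\end{lem}

\begin{proof}
It is enough to treat $\lambda_V$. Its derivative with respect to $b_j$ is
$$
\sum_{c(E)=V}|w'(A(E))|\ord_EG_j
-n_{j,V}\sum_{k\ge1}k\,\bigl|w'\bigl(1+k(1-b_j)\bigr)\bigr|.
$$
Only those $k$ with $k(1-b_j)<1+\delta$ contribute. For such $k$ and a
branch of $G_j$, blow up the center of the branch $k$ times over the
generic point of $V$. Let $E$ be the last exceptional divisor.

Each center lies on at most one exceptional divisor. This is clear for
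$k\le2$. For $k\ge3$ we have $b_j>1/2$, so $G_j$ is smooth at the generic
point of $V$. It follows that $A(E)\le1+k(1-b_j)$. The divisor $E$
determines $k$, and if $n$ branches lead to the same $E$, then
$\ord_EG_j\ge nk$. Since $|w'|$ is non-increasing, the derivative is
non-negative.
\end{proof}

\begin{prop}\label{count}
Consider an infinite sequence of flips of projective klt pairs
$(S_i,\Delta_i)$, and put $A_i=A_{S_i,\Delta_i}$. There are
$0<\eta\le1/4$ and a finite set $\Lambda\subset\mathbb R$ with the
following property. For every $\varepsilon>0$, the number of valuations
$v$ with
$$
A_i(v)\le2+\eta,\qquad\operatorname{dist}(A_i(v),\Lambda)>\varepsilon
$$
is bounded independently of $i\gg0$.
\end{prop}

\begin{proof}
After discarding finitely many steps, the finite set of exceptional
divisors with $A_i\le1$ is independent of $i$. Let
$(W_i,\Theta_i=\sum b_{ij}G_j)$ be a $\Q$-factorial crepant model that
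extracts exactly this set \cite[Corollary 1.4.3]{BCHM}. The $W_i$ are
isomorphic in codimension one, and $b_{ij}$ decreases to a limit
$b_{\infty j}$. Choose $\delta$ as in \ref{diff} for the first pair. It
then works for all of them.

Let $\Theta_i'$ be the divisor $\sum b_{i+1,j}G_j$ on $W_i$. Since
$K_{W_{i+1}}+\Theta_{i+1}$ is nef over the base of the $i$-th flip, the
negativity lemma gives $A_{W_i,\Theta_i'}\le A_{i+1}$. Apply Lemma
\ref{mono}, and then \eqref{open} with closed sets whose complements are
isomorphic. We get
$$
\mathcal D(W_i,\Theta_i)\ge\mathcal D(W_i,\Theta_i')
\ge\mathcal D(W_{i+1},\Theta_{i+1}).
$$
So the difficulties are bounded above by a constant $\mathcal D_0$. We now
drop the index $i$. Put $\epsilon_E=1$ for $E\in\mathcal N$ and
$\epsilon_E=0$ otherwise. Lemma \ref{betti} gives
\begin{equation}\label{bound}
\sum_{\operatorname{codim}c(E)\ge3}\bigl(w(A(E))-\epsilon_Ew(2)\bigr)
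+\sum_V\lambda_V(\Theta)\le\mathcal D_0,
\end{equation}
and every term on the left is non-negative.

Write $\Theta=\Theta^++\Theta^0$, where $\Theta^0$ collects the
components with $b_{\infty j}=0$. Put $\eta=\delta/2$. Let $\Lambda$ be
the finite set of numbers $m_0-\sum_j m_jb_{\infty j}$, with non-negative
integers $m_0\le3/\delta$ and $m_j$ such that
$m_jb_{\infty j}\le3/\delta$. We may assume that $\varepsilon\le\eta$, and
that all coefficients of $\Theta^0$ are at most $\varepsilon/4$.

Let $v$ be as in the statement. For $i\gg0$ it is not a multiple of a
divisor on $W$, since otherwise $A(v)$ would be close to $\Lambda$. As
$A(v)<2+2\delta$, we have $v=\ord_E$ with $E$ exceptional over $W$.
Suppose that $c(E)$ has codimension at least $3$. Then its term in
\eqref{bound} is at least $\varepsilon^2$; for $E\in\mathcal N$ this uses
$2\in\Lambda$.

Suppose next that $c(E)=V$ has codimension two. Then
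$$
v(\Theta)\le\mult_V\Theta\cdot A_W(v)\le(1-\delta)A_W(v),
$$
so the integer $A_W(v)$ is at most $3/\delta$. For $i\gg0$, the number
$A_{W,\Theta^+}(v)$ is therefore within $\varepsilon/2$ of $\Lambda$.
Hence $v(\Theta^0)\ge\varepsilon/2$. Let $E_V$ be the blow-up of $V$, and
put $\mu=\mult_V\Theta^0$. For the components of $\Theta^0$ we have
$\omega(b_j)=2\delta b_j+b_j^2$ and $\sum n_{j,V}b_j\le\mu$. Passing from
$\Theta^+$ to $\Theta$ raises the weight of $E_V$ by at least
$2\delta\mu+\mu^2$. Since $\lambda_V(\Theta^+)\ge0$, we obtain
$$
\lambda_V(\Theta)\ge\mu\max\{\mu-\varepsilon/4,0\}
+\sum_{\substack{c(F)=V\\F\ne E_V}}
\bigl(w(A_{W,\Theta}(F))-w(A_{W,\Theta^+}(F))\bigr).
$$
All the terms here are non-negative. If $E=E_V$, the first one is at
least $\varepsilon^2/8$. Otherwise the term with $F=E$ is at least
$\varepsilon^2/4$. So there are at most $8\mathcal D_0/\varepsilon^2$
valuations as in the statement.
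\end{proof}

We close with two consequences of Corollary \ref{lsc}. The first is
Shokurov's argument \cite{Sh}.

\begin{lem}\label{shok}
In a sequence of flips of projective klt pairs, let $a_i$ be the least
log discrepancy, before the $i$-th flip, of a divisor centered in the
flipping locus $\Exc_i$. If the $a_i$ have bounded denominators, then the
sequence is finite.
\end{lem}

\begin{proof}
Suppose that it is infinite. By Corollary \ref{lsc}, the $a_i$ take
finitely many values. After discarding finitely many steps, their minimum
$a$ is attained infinitely often by a divisor whose center has a fixed
dimension $k$. Let $M_i$ be the closed set $\{x\mid\mld_x\le a+k\}$ on the
$i$-th model. By \ref{ambro}, we have $\dim(M_i\cap\Exc_i)\le k$, with
equality infinitely often, and $\dim(M_{i+1}\cap\Exc_i^+)<k$. Moreover
$M_i\setminus\Exc_i=M_{i+1}\setminus\Exc_i^+$.

Consider the span of the algebraic cycles in $H_{2k}(M_i,\Q)$. By the
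localization sequence, its dimension never increases. It drops whenever
$\dim(M_i\cap\Exc_i)=k$, because a subvariety of a projective variety has
non-zero class. This is a contradiction.
\end{proof}

For a base curve, a version of the next lemma is proved by another method
in \cite[Proposition 2.5]{Tr}.

\begin{lem}\label{general}
Let $(X,B)$ be a projective $\Q$-factorial dlt pair with a surjection
onto a projective variety $Y$ of positive dimension. Consider a sequence
of extremal flips over $Y$ in which every flipping locus has finite image
in $Y$. Then all these images lie in one proper closed subset of $Y$.
\end{lem}

\begin{proof}
Choose a smooth dense open set $Y^\circ\subset Y$ over which the finitely
many closed sets $\{x\in X\mid\mld_x\le\alpha\}$ are topologically locally
trivial. Suppose that some flip occurs over $y\in Y^\circ$, and take the
first one. Over a small ball around $y$, it is a flip
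$X\dashrightarrow X^+$ of the original pair, with flipping locus in the
fiber over $y$. We work over this ball.

Let $a$ be the least log discrepancy of a divisor centered in $\Exc$. Let
$G$ be the center of such a divisor, and put $k=\dim G$. Let $M\supset G$
and $M^+$ be the closed sets $\{\mld_x\le a+k\}$ in $X$ and $X^+$. By local
triviality, $G$ is homologous in $M$ to a cycle $\Gamma$ in a nearby
fiber. So $\Gamma$ vanishes in
$$
H_{2k}(M,M\cap\Exc)\simeq H_{2k}(M^+,M^+\cap\Exc^+).
$$
As in Lemma \ref{shok}, $\dim(M^+\cap\Exc^+)<k$. Hence $\Gamma$ vanishes
in $H_{2k}(M^+)$. On the other hand, if $H$ is ample before the flip, its
transform $H^+$ is $\Q$-Cartier, and
$(H^+)^k\cdot\Gamma=H^k\cdot\Gamma=H^k\cdot G>0$. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}

We first combine the two preceding sections.

\begin{prop}\label{core}
Fix integers $N>0$ and $m\ge0$. Consider a sequence of flips of
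projective klt pairs $(S_i,\Delta_i)$ of dimension $d\le m+5$. Assume that
every point of every flipping locus has a neighborhood $S\subset S_i$ with
the following properties.
\begin{itemize}
\item $S$ is a fiber of a morphism $X\to T$ as in Theorem \ref{key}, with
$\dim T=m$.
\item $N(K_S+\Delta_i)$ is the restriction of a $\Q$-Cartier Weil divisor
$D$ on $X$ that is Cartier on $X\setminus S$.
\end{itemize}
Then the sequence is finite.
\end{prop}

\begin{proof}
Suppose that it is infinite. Take $\eta$ and $\Lambda$ from Proposition
\ref{count}, and choose $\varepsilon$ with
$4N\varepsilon\,\#\Lambda\le\eta/2$. Let $n_\varepsilon$ be the bound
given there. Let $i\gg0$, let $E$ be a divisor centered in the $i$-th
flipping locus, and let $r$ be the denominator of $NA_i(E)$. By Lemma
\ref{shok}, it is enough to bound $r$.

Work on a neighborhood $S$ as above that meets $c(E)$. Then
$NA_i(v)\equiv-v(D)$ for every valuation $v$ over $S$. Consider the
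positive integers $k$ for which $kA_S(E)$ is within $\eta$ of an integer.
They have density at least $\eta$, so they occupy at least $\eta r$
residue classes modulo $r$. For such a $k$ not divisible by $r$, take
$v_\pm$ from Theorem \ref{key} (1). Both numbers $A_S(v_\pm)$ are within
$\eta$ of an integer, and their sum is at most $5<6-2\eta$. So one of the
two valuations, say $v$, satisfies
$$
A_i(v)\le A_S(v)\le2+\eta,\qquad NA_i(v)\equiv\pm kNA_i(E).
$$
Thus at least $\eta r-1$ elements of $\frac1r\Z/\Z$ have the form
$\pm NA_i(v)$ with $A_i(v)\le2+\eta$. At most
$2(2N\varepsilon r+1)\#\Lambda$ of them are within $N\varepsilon$ of
$\pm N\Lambda$. By Proposition \ref{count}, there are at most
$2n_\varepsilon$ others. Therefore
$\eta r/2\le1+2\#\Lambda+2n_\varepsilon$.
\end{proof}

\begin{cor}\label{five}
Flips of projective lc pairs terminate in dimension at most $5$.
\end{cor}

\begin{proof}
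We use induction on the dimension. By \ref{lift} and Theorem \ref{st}, we
may assume that the pairs are $\Q$-factorial dlt and that the flips are
disjoint from the reduced part of the boundary. We remove that part and
apply Proposition \ref{core} with $m=0$.
\end{proof}

The proof of the next proposition uses Birkar's threshold argument
\cite{B1}, in the form given in \cite[Proposition 2.4]{Tr}.

\begin{prop}\label{six}
Let $(X,B)$ be a projective lc pair of dimension $6$, with a surjection
$f:X\to Y$ onto a projective variety. If $K_X+B$ is pseudo-effective, or
if $\dim Y>0$, then every sequence of flips over $Y$ is finite.
\end{prop}

\begin{proof}
Fix a rational number $\lambda\ge0$ and a finite set of coefficients.
Consider an infinite sequence of extremal flips of projective
$\Q$-factorial klt $6$-folds $(X_i,B_i)$ with these coefficients, together
with an effective Weil divisor $P_0$ and its transforms $P_i$. Call these
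data {\em bad} if $P_i-\lambda(K_{X_i}+B_i)$ is trivial on the flipping
curves for all $i$, and infinitely many flipping loci meet $P_i$.

We claim that bad data do not exist. Otherwise, by the ACC for log
canonical thresholds \cite{HMX}, we can choose them so that
$c=\operatorname{lct}(X_0,B_0;P_0)$ is maximal. The flips are also flips
of the lc pairs $(X_i,B_i+cP_i)$, and we lift them as in \ref{lift}. By
Theorem \ref{st} and Corollary \ref{five}, the lifted flips eventually
avoid the reduced part of the boundary. That part contains all the
exceptional divisors. Delete its components from the transforms of $B_i$
and $P_i$, and call the results $B'$ and $P'$.

The divisor $P_i-\lambda(K_{X_i}+B_i)$ is a pull-back from the base $Z_i$
of the flip. So $P'-\lambda(K+B')$ is trivial on the lifted flipping
curves, and the lifted flips are $(K+B')$-flips. If $\lambda>0$, all their
flipping loci meet $P'$. Suppose that $\lambda=0$ and that the $i$-th
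flipping locus meets $P_i$ over $z\in Z_i$. Then some lifted flipping
locus meets the fiber over $z$. This fiber lies in the pull-back of $P_i$,
so that locus meets $P'$. The new data are therefore bad. Their threshold
exceeds $c$, because the boundary $B'+cP'$ is klt. This proves the claim.

Now suppose that the given sequence is infinite. By \ref{lift} and Theorem
\ref{st}, we may assume that it consists of extremal flips of dlt pairs
away from $\lfloor B\rfloor$. These are flips of the klt pair
$(X,\{B\})$. If $K_X+B$ is pseudo-effective, Theorem \ref{nv} gives bad
data with $\lambda>0$, which is impossible. If $\dim Y>0$, the claim with
$\lambda=0$ shows that the flips eventually avoid the preimage of any given
effective Cartier divisor on $Y$. Taking an ample divisor, we may assume
that all flipping loci have finite images. We then take a divisor
containing the closed set of Lemma \ref{general}, and get a contradiction.
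\end{proof}

\begin{proof}[Proof of {\em Theorem \ref{main}}]
Suppose that the sequence $X_i\to Z_i\leftarrow X_{i+1}$ is infinite.
\setcounter{step}{0}
\begin{step}
A flip whose flipping locus dominates $C$ induces a flip of each component
of the geometric generic fiber of $h$. The other flips induce
isomorphisms. Such a component is a projective lc pair over a field
isomorphic to $\C$.

In case (1) it has dimension at most $5$. Otherwise we may assume that it
has dimension $6$. In case (3) its flips are over a base of positive
dimension. In case (2) with $\dim Y=1$, its log canonical divisor is
pseudo-effective. By Corollary \ref{five} and Proposition \ref{six}, we are
always in case (4). After discarding finitely many steps, no flipping locus
dominates $C$.
\end{step}

\begin{step}
By Lemma \ref{general}, all flips occur over a finite subset of $C$. So
there are a fiber $F=h^*P$ and a component $S$ of $F$ whose transforms
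$S_i$ meet infinitely many flipping loci.

The flips are also flips of the dlt pairs $(X_i,B_i+F_i)$. By Theorem
\ref{st} and Corollary \ref{five}, we may assume that they avoid all lc
centers of dimension at most $5$. In particular, they avoid the
intersections of $S_i$ with the other components of
$\lfloor B_i\rfloor+F_i$. A connected component of a flipping locus that
meets $S_i$ is contained in $F_i$. It is therefore contained in $S_i$ and
disjoint from those other components. The same holds for the flipped loci.
Near these loci, $S_i$ is the whole scheme-theoretic fiber over $P$.
\end{step}

\begin{step}
Define klt pairs $(S_i,\Delta_i)$ by
$$
K_{S_i}+\Delta_i=(K_{X_i}+S_i+\{B_i\})|_{S_i},
$$
and let $A_i$ denote their log discrepancies. Let $T_i$ be the
normalization of the image of $S_i$ in $Z_i$. By Step 2,
$-(K_{S_i}+\Delta_i)$ and $K_{S_{i+1}}+\Delta_{i+1}$ are ample over $T_i$,
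and the two boundaries have the same image on $T_i$. So $A_i\le A_{i+1}$.
Fix $N$ such that $N(K_{X_0}+B_0)$ is Cartier.

Suppose that $S_{i+1}\to T_i$ contracts a prime divisor $G$. Then
$A_i(G)<A_{i+1}(G)\le1$. At the generic point of $G$, the divisor
$S_{i+1}$ is smooth and Cartier, so $X_{i+1}$ is smooth. Hence
$A_{i+1}(G)\in\frac1N\Z$. Only finitely many divisors have $A_0<1$, so this
happens finitely often. From then on, each contraction of a divisor by
$S_i\to T_i$ lowers the rank of the group of divisor classes in homology,
and no step raises it. After discarding finitely many steps and omitting
the isomorphisms, we obtain an infinite sequence of flips of the pairs
$(S_i,\Delta_i)$.
\end{step}

\begin{step}
For each $i$, the pair $(X_i,B_i)$ is isomorphic to $(X_0,B_0)$ over a
punctured neighborhood of $P$. So $N(K_{X_i}+B_i)$ is Cartier there. By
Step 2, the hypotheses of Proposition \ref{core} hold with $m=1$ and
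$d=\dim X-1\le6$. This contradicts Step 3.
\end{step}
Hence the sequence is finite.
\end{proof}

\begin{rem}\label{left}
By Step 1 above and Example \ref{product}, the unrestricted form of Theorem
\ref{main} in dimension $7$ is equivalent to termination for all projective
lc pairs of dimension $6$. We have not proved this, nor any unrestricted
statement in higher dimension. The argument stops in Proposition
\ref{core}. For $d-m=6$, Theorem \ref{key} no longer guarantees valuations
of log discrepancy at most $2+\eta$, and larger ones are not controlled by
Proposition \ref{count}.
\end{rem}

\end{document}
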